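\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Exp}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\ET}{\mathbf{E}}
\newcommand{\PT}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bump}{\mathfrak{b}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ee}{\mathfrak{e}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The maximum deviation of the counting function\\ of the Riemann zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}
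\maketitle

\begin{abstract}
We determine, up to an error of order one, the largest deviation of the counting function of the zeros of $\zeta$ on a typical short interval at height $T$. For an interval of length $x/\log T$, with $x\to\infty$ and $x\le\log T$, it equals $\frac1\pi(\log x-\frac34\log\log x)$. On unit intervals we also find the order of the right tail. This is the tightness form of the Fyodorov--Hiary--Keating conjecture for the imaginary part of $\log\zeta$. Only the leading term was known, for intervals of fixed length and under the Riemann hypothesis. Our proof is unconditional.
\end{abstract}

Let $N(t)$ be the number of zeros $\rho$ of the Riemann $\zeta$ function with $0<\im\rho\le t$, counted with multiplicity. Its fluctuation $S(t)$ is defined by
\[
N(t)=\frac{\vartheta(t)}{\pi}+1+S(t),\qquad
\vartheta(t)=\im\log\Gamma\left(\tfrac14+\tfrac{it}2\right)-\tfrac t2\log\pi .
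\]
Away from the ordinates of the zeros, $\pi S(t)=\im\log\zeta(\frac12+it)$. Throughout, $\tau$ is uniform on $[T,2T]$.

The points $(\im\rho-\tau)\log T$ are conjectured to converge to the $\mathrm{Sine}_2$ process. Holcomb and Paquette \cite{HP} found the leading order of the maximum deviation of the $\mathrm{Sine}_\beta$ counting process in a window of size $x$. They conjectured that the correct centering is a multiple of
\[
m(x)=\log x-\tfrac34\log\log x,
\]
as for a log--correlated Gaussian field. We prove that the zeros of $\zeta$ themselves obey this law, at every scale between the mean spacing and $1$. We write $O_\Pr(1)$ for a quantity that is tight as $T\to\infty$.

\begin{theorem}\label{thm:main}
Let $x=x(T)\to\infty$ with $x\le\log T$. Put $H=x/\log T$ and $\overline S=\frac1H\int_\tau^{\tau+H}S(t)\,dt$. For either sign,
\[
\sup_{\tau\le t\le\tau+H}\pm\pi\bigl(S(t)-\overline S\bigr)=\log x-\tfrac34\log\log x+O_\Pr(1).
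\]
\end{theorem}

\noindent On unit intervals the average $\overline S$ may be omitted, and we also obtain the tail.

\begin{theorem}\label{thm:unit}
For either sign,
\[
\sup_{\tau\le t\le\tau+1}\pm\pi S(t)=\log\log T-\tfrac34\log\log\log T+O_\Pr(1).
\]
Moreover there are $c,C>0$ such that for all large $T$ and $1\le y\le\sqrt{\log\log T}$,
\[
c\,ye^{-2y}\le\Pr\Bigl(\sup_{\tau\le t\le\tau+1}\pm\pi S(t)>m(\log T)+y\Bigr)\le C\,ye^{-2y}.
\]
\end{theorem}

These theorems give the discrepancy and the rigidity of the zeros. Let $\gamma_1\le\gamma_2\le\cdots$ be the positive ordinates, and let $\mathfrak g_k$ be the Gram points, $\vartheta(\mathfrak g_k)=\pi k$.

\begin{corollary}\label{cor}
With $x$ and $H$ as in Theorem~\ref{thm:main},
\[
\sup_{\tau\le s\le t\le\tau+H}\Bigl|N(t)-N(s)-\frac{(t-s)\log T}{2\pi}\Bigr|=\frac2\pi m(x)+O_\Pr(1).
\]
For either sign,
\[
\max_{k:\,\gamma_k\in[\tau,\tau+1]}\pm(\gamma_k-\mathfrak g_k)=\frac{2\log\log T-\frac32\log\log\log T+O_\Pr(1)}{\log T}.
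\]
\end{corollary}

\noindent The proof also gives the order of the exponential moments of $S$, up to and including the exponent $|k|=1$ that governs the maximum.

\begin{theorem}\label{thm:moments}
For $|k|\le1$ and large $T$,
\[
c_k(\log T)^{k^2}\le\Exp e^{2\pi kS(\tau)}\le C_k(\log T)^{k^2}.
\]
The lower bound holds for every real $k$. Under the Riemann hypothesis, so does the upper bound.
\end{theorem}

For the real part of $\log\zeta$, the centering $m(\log T)$ and the tail $ye^{-2y}$ were predicted by Fyodorov, Hiary and Keating \cite{FHK}. After the work of \cite{Najnudel,ABBRS,HarperPartition}, tightness and the order of the tail were proved by Arguin, Bourgade and Radziwi\l\l\ \cite{ABR1,ABR2}. See \cite{AH} for mesoscopic intervals, and \cite{Ouimet} for a limit law near the critical line. For the circular $\beta$--ensembles, both the real and the imaginary part are understood at the level of limit laws \cite{CMN,PZ,LNPZ}.

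Much less was known for the imaginary part of $\log\zeta$. The closest result is that of Najnudel \cite{Najnudel}, who obtained the leading term $\log\log T$ in Theorem~\ref{thm:unit} under the Riemann hypothesis. He asked whether the hypothesis can be removed and whether the precision can be improved. Theorem~\ref{thm:unit} answers both questions. The difficulty is that the upper bounds for the real part rest on moments of $\zeta$, while $e^{2\pi S}$ is not a function of the value of $\zeta$. For the moments in Theorem~\ref{thm:moments}, Najnudel \cite{NajnudelMoments} proved the conditional bound $(\log T)^{k^2+\epsilon}$. Inoue \cite{Inoue} improved it, and also gave an unconditional bound. The point of Theorem~\ref{thm:moments} is that its unconditional range reaches $|k|=1$.

A proof of the Riemann hypothesis has been announced by Alp\"oge, as reported in \cite{Xu}. We make no use of it. To our knowledge, Theorems~\ref{thm:main} and~\ref{thm:unit} are new under that hypothesis as well.

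\subsection*{Heuristic}

Put $\ell=\log T$. The sums $\im\sum_{\log p\le e^j}p^{-1/2-it}$, for $t$ in a unit interval, resemble a branching random walk with steps of variance $\frac12$. The chance that its maximum exceeds $m(\ell)+y$ decays roughly like $e^{-2y}$. The question is how much $\pi S$ can gain over this walk.

For a nontrivial zero write $\gamma_\rho=(\rho-\frac12)/i$. With a small constant $\kappa$, let
\[
\Omega=\bigl\{z\in\C:\ |\im z|\le1+\kappa\log(1+|\re z|)\bigr\},
\]
and let $\mathcal Z_L(t)$ be the condition
\[
\mathcal Z_L(t):\qquad \frac{\ell}{L}(\gamma_\rho-t)\in\Omega\quad\text{for every nontrivial zero }\rho .
\]
It says that the zeros near height $t$ are within about $L/\ell$ of the critical line. Under this condition the gain is at most about $L/2$. We fix $\eta=1/200$.

\begin{proposition}\label{prop:explicit}
There are constants $\kappa\in(0,1]$, $D\ge3$, $C$, and smooth functions $w_\pm:[0,\infty)\to\C$, equal to $1$ at $0$ and vanishing on $[D,\infty)$, with the following property. If $T\le t\le2T+1$, $D\le L\le\ell$ and $\mathcal Z_L(t)$ holds, then
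\[
\pm\Bigl(\pi S(t)-\im\sum_{q\ge2}\frac{\Lambda(q)}{q^{1/2+it}\log q}\,w_\pm\Bigl(\frac{L\log q}{\ell}\Bigr)\Bigr)\le(1+\eta)\frac L2+C .
\]
\end{proposition}

\noindent The proof is postponed to Section~\ref{sec:background}.

A gain of $L/2$ makes a high point about $e^L$ times more likely. On the other hand, a mollifier of length $T^\theta$ shows that $\mathcal Z_L$ fails with probability at most about $e^{-2\theta L}$, as in the density theorems of Selberg, Jutila and Conrey \cite{Selberg,Jutila,Conrey}. So zeros off the line are harmless as soon as we can take $\theta>\frac12$. This has to be done while conditioning on the path of the walk, which amounts to twisting the mollifier by a short Dirichlet polynomial. The mean value theorem of Bettin, Chandee and Radziwi\l\l\ \cite{BCR} allows arbitrary coefficients for $\theta<\frac{17}{33}$, and this is just enough.

Several of our tools come from earlier work. Approximating $S(t)$ at a scale dictated by the nearby zeros is Selberg's idea \cite{Selberg}. Band--limited majorants were inserted in the explicit formula, under the Riemann hypothesis, in \cite{GG,CCM}. Dividing by $\cosh$ to get positivity in a strip is the device of Odlyzko and Poitou \cite{Poitou}. Stopping at the first atypical range of primes is Harper's refinement \cite{HarperMoments} of Soundararajan's method \cite{Sound}. Barriers go back to Bramson \cite{Bramson}. Their encoding by Dirichlet polynomials inside twisted moments is from \cite{HarperPartition,ABR1}, and the outline of our lower bound follows \cite{ABR2}.

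\begin{remark}
We do not prove convergence in law. The limit should depend on the local statistics of the zeros, which remain conjectural. Our statistic corresponds to the one--sided count of \cite[Remark 5]{HP}, whose leading constant at $\beta=2$ is $1/\pi$. We do not treat the symmetric count $N(\tau+h)-N(\tau-h)$, for which the balance above would call for $\theta>1/\sqrt2$.
\end{remark}

\section{Background tools}\label{sec:background}

The letters $c,C$ denote positive constants that may change from line to line. They are absolute unless a dependence is indicated. We assume that $x\le\ell$ is large, and we write
\[
H=x/\ell,\qquad n=\log x,\qquad m=m(x),\qquad \nu=m/n\in[\tfrac34,1],\qquad t_h=\tau+Hh .
\]
We fix a sign $\sigma\in\{\pm1\}$ and study $\sigma\pi S(t_h)$ for $h\in[0,1]$.

\subsection*{Delayed proof from the introduction}

\begin{proof}[Proof of Proposition~\ref{prop:explicit}]
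For real functions $w_0,w_1$ on $[0,\infty)$, put
\[
F(z)=\frac12-\frac1\pi\int_0^\infty w_0(u)\frac{\sin uz}{u}\,du+\frac1\pi\int_0^\infty w_1(u)\cos uz\,du .
\]
We first find smooth $w_0,w_1$, supported in $[0,D]$, with $w_0(0)=1$, $w_1(0)=1+\eta$ and
\begin{equation}\label{eq:major}
\re F(z)\ge\one\{\re z\le0\}\qquad\text{for all }z\in\Omega .
\end{equation}

Let $a=1+\eta/2$, and let $F_\infty$ correspond to $w_0=\sech au$ and $w_1=a\sech au+\frac\eta2e^{-2u}$. For $|\im z|<a$ write $\frac{\pi z}{2a}=s+i\varphi$. Since $\int_0^\infty\sech au\cos uz\,du=\frac\pi{2a}\sech\frac{\pi z}{2a}$,
\[
F_\infty(z)=\frac2\pi\arctan(e^{-s-i\varphi})+\frac12\sech(s+i\varphi)+\frac{\eta}{\pi(4+z^2)} .
\]
Let $\alpha\in(0,\pi)$ be the argument of $\sinh s+i\cos\varphi$. The first term has real part $\alpha/\pi$. The second has real part
\[
\frac12\,\frac{\cosh s\cos\varphi}{\sinh^2s+\cos^2\varphi}\ge\frac12\sin\alpha .
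\]
If $s\le0$, then $\alpha\ge\frac\pi2$ and so $\frac12\sin\alpha\ge1-\alpha/\pi$. Therefore
\[
\re F_\infty(z)\ge\one\{\re z\le0\}+\frac{c}{1+|z|^2}\qquad\text{for }|\im z|\le1+\eta/4 .
\]

Now multiply $w_0$ and $w_1$ by $\chi(u/D)$, where $\chi$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. This defines $F$. Two integrations by parts give $|F-F_\infty|\le Ce^{-\eta D/8}(1+|z|^2)^{-1}$ for $|\im z|\le1+\eta/4$. We fix $D\ge3$ so large that the inequality in \eqref{eq:major} holds in this strip.

The function $\chi(u/D)\sech au$ extends to an even smooth function supported in $[-D,D]$. Its cosine transform is thus $O(e^{D|\im z|}(1+|z|)^{-4})$. We use this for the derivative of the sine integral and for the first part of $w_1$. For the second part of $w_1$ we integrate by parts three times. The result is
\begin{equation}\label{eq:Ftail}
F(z)=\one\{\re z\le0\}+\frac{\eta}{\pi z^2}+O\bigl(e^{D|\im z|}|\re z|^{-3}\bigr),\qquad|\re z|\ge1 .
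\end{equation}
So there is a $y_0$ such that the inequality in \eqref{eq:major} holds when $|\re z|\ge y_0$ and $|\im z|\le1+\frac1{2D}\log(1+|\re z|)$. Taking $\kappa\le\frac1{2D}$ with $\kappa\log(1+y_0)\le\eta/4$ proves \eqref{eq:major}. By oddness and Fourier inversion we also have
\begin{equation}\label{eq:excess}
\int_\R\bigl(F(y)-\one\{y\le0\}\bigr)dy=w_1(0)=1+\eta .
\end{equation}

Put $\Delta=\ell/L\ge1$ and $\phi(r)=F(\Delta(r-t))+F(\Delta(-r-t))-1$. Then $\phi(r)=\int_\R\hat\phi(v)e^{ivr}dv$, where
\[
\pi\hat\phi(v)=w_0(|v|/\Delta)\frac{\sin vt}{v}+\frac1\Delta w_1(|v|/\Delta)\cos vt .
\]
This function is even, Lipschitz and compactly supported. The Guinand--Weil explicit formula \cite[Theorem 12.13]{MV} reads
\[
\sum_\rho\phi(\gamma_\rho)=2\phi(i/2)+\frac1\pi\int_\R\phi(r)\vartheta'(r)\,dr-2\sum_{q\ge2}\frac{\Lambda(q)}{\sqrt q}\hat\phi(\log q).
\]
Since $-\gamma_\rho=\gamma_{1-\rho}$, the condition $\mathcal Z_L(t)$ and \eqref{eq:major} give $\re\phi(\gamma_\rho)\ge\one\{|\im\rho|\le t\}$. The left side is therefore at least $2N(t)$. By \eqref{eq:Ftail} and $D\Delta\le\ell$ we have $\phi(i/2)=O(1)$. Since $\vartheta'(r)=\frac12\log(2+|r|)+O(1)$, we have $\vartheta'(t+v)=\ell/2+O(\log(2+|v|))$. Hence \eqref{eq:Ftail} and \eqref{eq:excess} give
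\[
\frac12\int_\R\phi\,\vartheta'=\vartheta(t)+(1+\eta)\frac L2+O(1).
\]
This proves the claim for the upper sign, with $w_+(u)=w_0(u)-iuw_1(u)$. For the lower sign use $1-F(-z)$, whose real part is at most $\one\{\re z\le0\}$ on $\Omega$. The only effect is to change the sign of $w_1$.
\end{proof}

\subsection*{Sums over primes}

We work with functions of $X=(X_p)_{p\le T}$, where $|X_p|=1$. Under $\Pr$ and $\Exp$ they are evaluated at $X_p=p^{-i\tau}$. Under $\PT$ and $\ET$ the $X_p$ are independent and uniform, and $\|\cdot\|_2$ is the norm of $L^2(\PT)$. We extend $X$ completely multiplicatively. A \emph{polynomial of height at most $A$} is a linear combination of the $X_a\overline{X_b}$ with $a,b\le A$. Heights multiply under products.

For $l\in\Z$ let $\mathcal P_l=\{p\le T:e^{l-1}<H\log p\le e^l\}$. These primes are at most $T^{e^{l-n}}$, and $\sum_{p\in\mathcal P_l}1/p\le C$. With $X_p(h)=X_pp^{-iHh}$, define
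\begin{gather*}
Q_l(h)=\sum_{p\in\mathcal P_l}\frac{X_p(h)}{\sqrt p},\qquad
Y_l(h)=\sigma\im\sum_{p\in\mathcal P_l}\Bigl(\frac{X_p(h)}{\sqrt p}+\frac{X_p(h)^2}{2p}\Bigr),\\
R_l(h)=1+\int_\R|Q_l(h+e^{-l}v)|\frac{dv}{\pi(1+v^2)} .
\end{gather*}
Any $\varphi\in C^2[e^{-1},1]$ has a compactly supported extension whose Fourier transform is at most $C\|\varphi\|_{C^2}(1+v^2)^{-1}$. Hence
\begin{equation}\label{eq:multiplier}
\Bigl|\sum_{p\in\mathcal P_l}\varphi(e^{-l}H\log p)\frac{X_p(h)}{\sqrt p}\Bigr|\le C\|\varphi\|_{C^2}R_l(h).
\end{equation}
Bounding the squares of primes trivially, and using that $\log(1+v^2)$ is $1$--Lipschitz, we get
\begin{equation}\label{eq:R}
|Y_l(h)|+e^{-l}|Y_l'(h)|\le C_0R_l(h),\qquad R_l(h')\le\exp(e^l|h-h'|)R_l(h).
\end{equation}

The walk, the part of the field that is nearly constant on the window, and a bound for the variation of that part are
\[
P_j(h)=\sum_{l=1}^jY_l(h),\qquad U=\sum_{l\le0}Y_l(0),\qquad R_*=\sum_{l\le0}e^lR_l(0)\ge1 .
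\]
When $H=1$, both $U$ and $R_*$ are bounded by absolute constants. Put $B_l=e^{3(n-l)/4}$ and $j(L)=\lceil n+\log(D/L)\rceil$, and define the events
\[
\mathcal G_j(h)=\{R_l(h)\le B_l\text{ for }1\le l\le j\},\qquad
\mathcal H_L(h)=\mathcal Z_L(t_h)\cap\mathcal G_{j(L)}(h).
\]
Let $\mathcal G_j^+(h)$ be defined like $\mathcal G_j(h)$, with $eB_l$ in place of $B_l$.

\begin{proposition}\label{prop:approx}
Let $h\in[0,1]$ and $eD\le L\le x$. On $\mathcal H_L(h)$,
\[
\bigl|\sigma\pi S(t_h)-U-P_{j(L)}(h)\bigr|\le(1+\eta)\frac L2+CL^{3/4}+CR_* .
\]
\end{proposition}

\begin{proof}
Let $j=j(L)$. The sums in Proposition~\ref{prop:explicit} involve only primes in the $\mathcal P_l$ with $l\le j$. Cubes and higher powers contribute $O(1)$. We have $Le^l/x\le Ce^{l-j}$. So by \eqref{eq:multiplier} for primes, and trivially for their squares, replacing $w_\pm$ by $1$ on $\mathcal P_l$ costs at most $Ce^{l-j}R_l(h)$. The sum of these costs over $1\le l\le j$ is at most $CB_j\le CL^{3/4}$. By \eqref{eq:R}, the sum over $l\le0$ is at most $CR_*$, and so is $|\sum_{l\le0}Y_l(h)-U|$.
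\end{proof}

Under $\PT$, Hoeffding's inequality shows that $Q_l(h)$ and $Y_l(h)$ are subgaussian, uniformly in $l$ and $h$. For an integer $k\ge1$, Jensen's inequality then gives
\begin{equation}\label{eq:M}
R_l(h)^{2k}\le\mathcal M_{l,k}:=4^k\Bigl(1+\int_\R|Q_l(h+e^{-l}v)|^{2k}\frac{dv}{\pi(1+v^2)}\Bigr),\qquad\|\mathcal M_{l,k}\|_2\le(Ck)^k .
\end{equation}
The function $\mathcal M_{l,k}$ is a polynomial of height at most $T^{ke^{l-n}}$.

Let $g,g_1,g_2,\dots$ be independent centered Gaussians of variance $\frac12$. We write $G=(G_1,G_2,\dots)$ for a random walk with such steps, of whatever length the context requires. For $1\le l\le n-1$ put
\[
d_l=\min(l,n-l),\qquad\delta_l=d_l^{-2},\qquad r_l=\lceil d_l^{1/40}\rceil .
\]

\begin{proposition}\label{prop:block}
Let $1\le l\le n-1$, let $h\ne h'$ lie in $[0,1]$, and let $I,I'$ be intervals. Then
\begin{align}
|\PT(Y_l(h)\in I)-\Pr(g\in I)|&\le Ce^{-l/4},\label{eq:BE1}\\
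|\PT(Y_l(h)\in I,\,Y_l(h')\in I')-\Pr(g\in I)\Pr(g\in I')|&\le C(e^l|h-h'|)^{-1/4}.\label{eq:BE2}
\end{align}
There are real polynomials $f_I^\pm$ in $(X_p)_{p\in\mathcal P_l}$, of height at most $T^{Ce^{-(n-l)/2}}$, with
\begin{equation}\label{eq:sandwich}
f_I^-\le\one\{Y_l(h)\in I\}\le f_I^+,\qquad\|f_I^+-f_I^-\|_2\le Ce^{-cd_l}.
\end{equation}
\end{proposition}

\begin{proof}
On $\mathcal P_l$ we have $\log p\ge e^{l-1}$. So $\sum_{\mathcal P_l}p^{-3/2}\le Ce^{-l}$, and the prime number theorem gives
\[
\ET\,Y_l(h)Y_l(h')=\int_{e^{l-1}}^{e^l}\cos((h-h')u)\frac{du}{2u}+O(e^{-l}).
\]
This is $\frac12+O(e^{-l})$ on the diagonal, and $O(1/(e^l|h-h'|))$ off it. Smooth the indicator functions at scale $w\le1$, replace the summands by Gaussians (Lindeberg's method), and adjust the covariance. The error is $O(w+w^{-3}\epsilon)$, with $\epsilon=e^{-l}$ in \eqref{eq:BE1} and $\epsilon=1/(e^l|h-h'|)$ in \eqref{eq:BE2}. We may assume $\epsilon\le1$, and we take $w=\epsilon^{1/4}$.

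Let $A=e^{d_l/4}$. Enlarge or shrink $I$ by $A^{-1/2}$ at each end, convolve the indicator with the Fej\'er kernel of exponential type $A$, and add $\pm CA^{-1/2}$. This gives bounded functions $\varphi^-\le\one_I\le\varphi^+$ of type $A$ with
\[
\varphi^+(y)-\varphi^-(y)\le CA^{-1/2}+\one\{\dist(y,\partial I)\le2A^{-1/2}\}.
\]
By \eqref{eq:BE1}, $\|(\varphi^+-\varphi^-)(Y_l(h))\|_2\le Ce^{-cd_l}$. By Bernstein's inequality, $\varphi^\pm$ differs from its Taylor polynomial of degree $2k-1$ by at most $C(Ay)^{2k}/(2k)!$ on $\R$. Let $f_I^\pm$ be that Taylor polynomial, plus or minus this bound, evaluated at $Y_l(h)$. The bound has norm at most $C(CA^2/k)^k$. This is at most $C2^{-k}$ if $k=\lceil C'A^2\rceil$ with $C'$ large. The height is at most $T^{4ke^{l-n}}$.
\end{proof}

We fix a large absolute constant $n_*$ with the following property. Take for each $1\le l\le n-n_*$ either a product of at most two polynomials from \eqref{eq:sandwich}, or one $\mathcal M_{l,k}$ with $k\le eB_l$. Then the product over $l$ has height at most $T^{1/2000}$. This is possible because the $l$th factor has height at most $T^{Ce^{-(n-l)/4}}$.

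\subsection*{Oscillatory integrals}

Our one deep input is \cite[Theorem 1]{BCR}. It states that if $\phi$ is smooth and supported in $[1,2]$, and $A(s)=\sum_{d\le T^\theta}a_dd^{-s}$ with $a_d\ll_\epsilon d^\epsilon$ and $\theta<\frac{17}{33}$, then
\begin{multline}\label{eq:BCR}
\int_\R|\zeta A(\tfrac12+it)|^2\phi(t/T)\,dt
=\sum_{d,d'}\frac{a_d\overline{a_{d'}}}{[d,d']}\int_\R\Bigl(\log\frac{t\,(d,d')^2}{2\pi dd'}+2\gamma\Bigr)\phi(t/T)\,dt\\
+O\bigl(T^{\frac3{20}+\frac{33}{20}\theta+\epsilon}+T^{\frac13+\epsilon}\bigr).
\end{multline}
Here $\gamma$ is Euler's constant. For $\theta\le0.5121$ the error is $O(T^{0.995})$.

Fix a smooth $\omega:\R\to[0,1]$ that equals $1$ on $[0,0.51]$ and is supported in $[-1,0.511]$. Write $\omega(u)=\int\hat\omega(\xi)e^{-i\xi u}d\xi$, and define the mollifier
\[
M(s)=\sum_{d\ge1}\mu(d)\,\omega\Bigl(\frac{\log d}{\ell}\Bigr)d^{-s}.
\]
A \emph{$\xi$--weight} is a product $W=\prod_{p\le T}W_p(X_p)$ of positive functions such that
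\begin{equation}\label{eq:weight}
\ET\log W_p=0,\qquad|\log W_p|\le\frac{C}{\sqrt p}\min\Bigl(1,(1+|\xi|)\frac{\log p}{\ell}\Bigr).
\end{equation}

\begin{proposition}\label{prop:mean}
Let $f$ be a nonnegative polynomial of height at most $T^{1/1000}$. Then
\begin{equation}\label{eq:mean}
\Exp f=(1+O(T^{-1/2}))\,\ET f,
\end{equation}
and for $|v|\le T^{1/2}$,
\begin{equation}\label{eq:twisted}
\Exp\bigl[f\,|\zeta M(\tfrac12+i\tau+iv)|^2\bigr]\le C\,\ET f+C\int_\R|\hat\omega(\xi)|\sup_W\ET[fW]\,d\xi,
\end{equation}
where the supremum is over $\xi$--weights.
\end{proposition}

\begin{proof}
Write $f=\sum c_{a,b}X_a\overline{X_b}$, with coprime $a,b\le T^{1/1000}$. Since $f\ge0$, we have $|c_{a,b}|\le c_{1,1}=\ET f$. For $a\ne b$ we have $|\Exp(a/b)^{-i\tau}|\le CT^{-0.999}$. This gives \eqref{eq:mean}.

For \eqref{eq:twisted} put $t=\tau+v$. This rotates the variables of $f$, and rotations preserve the class of $\xi$--weights. Majorize the density of $t$ by $T^{-1}(\phi(t/0.8T)+\phi(t/1.2T))$, with a fixed $\phi\ge0$. We have
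\[
f|M|^2=\sum_{a,b}c_{a,b}\sqrt{ab}\,A_a\overline{A_b},\qquad A_a(s)=a^{-s}M(s),
\]
at $s=\frac12+it$. Each $A_a$ has coefficients bounded by $1$ and length at most $T^{0.512}$. Apply the polarized form of \eqref{eq:BCR} to each term. The errors contribute $O(T^{0.003-0.005}\ET f)$ to the expectation.

To bound the main term, introduce the product of Poisson kernels
\[
\mathcal K_\alpha=\prod_{p\le T}\sum_{k\in\Z}\frac{X_p^k}{p^{|k|(1/2+\alpha)}}
=\prod_{p\le T}\frac{1-p^{-1-2\alpha}}{(1-X_pp^{-1/2-\alpha})(1-\overline{X_p}p^{-1/2-\alpha})},\qquad|\alpha|\le1/\ell .
\]
For $d,d'\le T$ it satisfies
\[
\frac{\ET[X_d\overline{X_{d'}}\mathcal K_\alpha]}{\sqrt{dd'}}=\frac1{[d,d']}\Bigl(\frac{(d,d')^2}{dd'}\Bigr)^\alpha .
\]
Let $M(X)=\sum_d\mu(d)\omega(\log d/\ell)X_d/\sqrt d$ and $\mathcal I(\alpha)=\ET[f|M(X)|^2\mathcal K_\alpha]$. The main terms add up to $c_1\mathcal I(0)+c_2\mathcal I'(0)$, with $c_1=O(\ell)$ and $c_2=O(1)$. By Cauchy's estimate this is at most $C\ell\max_{|\alpha|=1/\ell}|\mathcal I(\alpha)|$. On that circle, Mertens' estimates give $\prod_{p\le T}|1-p^{-1-2\alpha}|\le C/\ell$. Also
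\[
M(X)=\int_\R\hat\omega(\xi)\prod_{p\le T}(1-X_pp^{-1/2-i\xi/\ell})\,d\xi .
\]
By Cauchy--Schwarz, $\ell|\mathcal I(\alpha)|\le C\int|\hat\omega(\xi)|\,\ET[f\prod_pW_p]\,d\xi$, where
\[
W_p=\frac{|1-X_pp^{-1/2-i\xi/\ell}|^2}{|1-X_pp^{-1/2-\alpha}|\,|1-X_pp^{-1/2-\bar\alpha}|}.
\]
The logarithm of each of these moduli has mean zero. Comparing each with $\log|1-X_pp^{-1/2}|$ gives \eqref{eq:weight}.
\end{proof}

\subsection*{Tilting}

The next proposition is the core of the proof. It shows that a zero density estimate with exponent larger than $1$ survives when $\Pr$ is tilted by a function of the whole path of the walk.

Call $\Psi:\R^j\to(0,\infty)$ \emph{$\lambda$--regular} if $\Psi(u)\le e^{\lambda\|u-u'\|_\infty}\Psi(u')$ for all $u,u'$. For $j=0$, $\Psi$ is a constant. Put
\[
K_j(h)=\sum_{l=1}^jR_l(h)\one\{R_l(h)\ge r_l\}.
\]

\begin{proposition}\label{prop:tilt}
Let $h\in[0,1]$ and $0\le j\le n-n_*$. Let $\Psi$ be $\lambda$--regular on $\R^j$, and put
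\[
\Theta=\Psi(P_1(h),\dots,P_j(h))\,e^{\lambda K_j(h)}\,\one\{\mathcal G_j^+(h)\}.
\]
Then, for $2/\kappa\le L\le\ell$,
\begin{align}
\Exp\,\Theta&\le C_\lambda\,\Exp\Psi(G),\label{eq:t1}\\
\Exp[\Theta;\,R_{j+1}(h)>B_{j+1}]&\le C_\lambda\exp\bigl(-c(n-j)e^{n-j}\bigr)\,\Exp\Psi(G),\label{eq:t2}\\
\Exp[\Theta;\,\mathcal Z_L(t_h)^c]&\le C_\lambda\,e^{-1.01L}\,\Exp\Psi(G).\label{eq:t3}
\end{align}
\end{proposition}

\begin{proof}
In this proof $C$ may depend on $\lambda$. We begin by majorizing $\Theta$ by a polynomial. For $y\in\delta_l\Z$ with $|y|\le C_0r_l+1$, let $f_{l,y}$ be the polynomial $f^+_{[y,y+\delta_l)}$ of \eqref{eq:sandwich}, except that for $y=0$ we add to it
\[
f_{l,*}=\sum_{r_l\le r\le eB_l}e^{\lambda(C_0+1)(r+1)}r^{-2r}\mathcal M_{l,r}.
\]
By \eqref{eq:M}, $\|f_{l,*}\|_2\le Ce^{-r_l}$. We claim that
\[
\Theta\le f:=C\sum_{y_1,\dots,y_j}\Psi(y_1,y_1+y_2,\dots,y_1+\dots+y_j)\prod_{l=1}^jf_{l,y_l}.
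\]
Indeed, one term of the sum is enough. If $R_l(h)<r_l$, choose $y_l$ with $Y_l(h)\in[y_l,y_l+\delta_l)$. These roundings change $\Psi$ by a bounded factor, as $\sum\delta_l\le C$. If $r=\lfloor R_l(h)\rfloor\ge r_l$, choose $y_l=0$. The $r$th term of $f_{l,*}$ then pays both for the change in $\Psi$ and for the factor $e^{\lambda R_l(h)}$. The polynomial $f$ is nonnegative, and its height is at most $T^{1/2000}$.

Next we show that for every $\xi$--weight $W$,
\begin{equation}\label{eq:fW}
\ET[fW]\le C(2+|\xi|)^C\,\Exp\Psi(G).
\end{equation}
Let $W_{(l)}=\prod_{p\in\mathcal P_l}W_p$ and $\epsilon_l=\min(1,(1+|\xi|)e^{l-n})$. Jensen's and Hoeffding's inequalities give $\ET W_{(l)}\ge1$ and $\ET W_{(l)}^2\le e^{C\epsilon_l^2}$. Hence $\|W_{(l)}-1\|_2\le C\epsilon_l$.

Let $\psi$ be $\lambda$--regular on $\R$, normalized by $\Exp\psi(g)=1$. Then $\psi(y)+|\psi'(y)|\le Ce^{\lambda|y|}$ almost everywhere. By \eqref{eq:BE1} and the subgaussian tails, the distribution functions of $Y_l(h)$ and $g$ differ at $y$ by at most $Ce^{-l/8-cy^2}$. So $\ET\psi(Y_l(h))\le1+Ce^{-l/8}$, and also $\|\psi(Y_l(h))\|_2\le C$. By \eqref{eq:sandwich}, the sum $\sum_y\psi(y)f_{l,y}$ is at most $e^{\lambda\delta_l}\psi(Y_l(h))$ plus a remainder of norm at most
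\[
Cd_l^2r_le^{\lambda C_0r_l}e^{-cd_l}+Ce^{-r_l}\le Cd_l^{-2}.
\]
By Cauchy--Schwarz, every $\lambda$--regular $\psi$ therefore satisfies
\[
\sum_y\psi(y)\,\ET[f_{l,y}W_{(l)}]\le(1+Cd_l^{-2}+C\epsilon_l)\,\Exp\psi(g).
\]
As a function of one increment, $\Psi$ is $\lambda$--regular. The sets $\mathcal P_l$ are disjoint, so we may use this inequality to replace $y_1,\dots,y_j$ by $g_1,\dots,g_j$, one at a time. Each $l\notin[1,j]$ contributes the factor $\ET W_{(l)}\le1+C\epsilon_l$. Since $\sum_{l\le n+1}\epsilon_l\le C\log(2+|\xi|)$, we obtain \eqref{eq:fW}.

Taking $W=1$ and using \eqref{eq:mean} proves \eqref{eq:t1}. For \eqref{eq:t2}, multiply $f$ by $B_{j+1}^{-2k}\mathcal M_{j+1,k}$, with $k=\lfloor e^{n-j-1}/2000\rfloor$. The product has height at most $T^{1/1000}$. Under $\PT$ the new factor is independent of $f$. By \eqref{eq:M} its mean is at most $e^{-k(n-j)/4}$, provided $n_*$ was chosen large enough.

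It remains to prove \eqref{eq:t3}. Regard
\[
\Phi(z)=\zeta M(\tfrac12+i\tau+z)-1
\]
as an analytic function of $z$ with values in $L^2(\Theta\,d\Pr)$, and write $\|\cdot\|$ for the norm of that space. If $\re z=0$ and $|\im z|\le T^{1/2}$, then \eqref{eq:twisted}, \eqref{eq:fW} and the rapid decay of $\hat\omega$ give $\|\Phi(z)\|^2\le C\,\Exp\Psi(G)$. The Dirichlet coefficients of $\zeta M-1$ vanish up to $T^{0.51}$ and are bounded by the divisor function. So $|\Phi(z)|\le CT^{-0.51\cdot199}\le CT^{-0.507\cdot200}$ when $\re z=200$. Between these two lines $|\Phi|\le T^2$.

For $|v|\le T^{1/3}$, apply the maximum principle to $T^{0.507z}e^{(z-iv)^2}\Phi(z)$ on the rectangle $0\le\re z\le200$, $|\im z-v|\le T^{1/3}$. Using \eqref{eq:t1} on three of the sides, we get
\begin{equation}\label{eq:threelines}
\|\Phi(u+iv)\|^2\le CT^{-1.014u}\,\Exp\Psi(G),\qquad0\le u\le1,\quad|v|\le T^{1/3}.
\end{equation}

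Suppose that $\mathcal Z_L(t_h)$ fails. By the symmetry of the zeros, there is a zero $\rho=\frac12+it_h+(u_0+iv_0)/\ell$ with
\[
\ell/2>u_0>L+\kappa L\log(1+|v_0|/L).
\]
Since $\kappa L\ge2$, this forces $|v_0|/\ell\le T^{1/4}$. At $\rho$ we have $|\zeta M-1|=1$. By subharmonicity, the integral of $|\Phi(iHh+(u+iv)/\ell)|^2$ over the unit disc around $(u_0,v_0)$ is at least $\pi$. This disc lies in the deterministic region
\[
L-2+\kappa L\log(1+|v|/L)\le u\le\ell,\qquad|v|\le2\ell T^{1/4}.
\]
Integrating \eqref{eq:threelines} over this region, we bound the left side of \eqref{eq:t3} by
\[
Ce^{-1.014L}\int_\R(1+|v|/L)^{-2}dv\cdot\Exp\Psi(G)\le Ce^{-1.01L}\,\Exp\Psi(G).\qedhere
\]
\end{proof}

\subsection*{Ballot bounds}

For an integer $1\le j\le n$ and real $a,b\ge1$, define
\begin{gather*}
\bump_j(s)=(1+\min(s,j-s))^{1/4}-1,\qquad\ee_j=j^{-3/2}e^{-\nu^2j},\\
\mathcal C_j(a,b)=\bigl\{u\in\R^j:\ u_i-\nu i\le a+\bump_j(i)\text{ for all }i,\ \ u_j-\nu j\ge a-b\bigr\}.
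\end{gather*}
The function $\Psi_{j,a,b}(u)=\exp(-3\dist_\infty(u,\mathcal C_j(a,b)))$ is $3$--regular. We have $\nu^2j=j-\frac{3j}{2n}\log n+O(1)$ and $\frac jn\log n\le1+\log j$. Hence
\begin{equation}\label{eq:ej}
\ee_j\le Ce^{-j},\qquad\text{and}\qquad\ee_j\ge ce^{-j}\ \text{ if }j\ge n-\sqrt n .
\end{equation}
Estimates of the following kind are classical. We include a short proof.

\begin{proposition}\label{prop:ballot}
We have
\begin{equation}\label{eq:ballotU}
\Exp\Psi_{j,a,b}(G)\le C\,ab\,e^{-2\nu(a-b)}\ee_j .
\end{equation}
If $1\le a\le3\sqrt j$, then
\begin{equation}\label{eq:ballotL}
\Pr\bigl(G_i-\nu i\le a-\bump_j(i)\text{ for all }i\le j,\ \ G_j-\nu j\ge a-1\bigr)\ge c\,a\,e^{-2\nu a}\ee_j .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathsf B$ be a Brownian bridge on $[0,j]$ from $a>0$ to $z>0$, with variance $\frac12$ per unit time. Then $\Pr(\mathsf B\ge0)=1-e^{-4az/j}$. We claim that
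\begin{equation}\label{eq:curved}
\Pr(\mathsf B+\bump_j\ge0)\le C\,\Pr(\mathsf B\ge0),\qquad\Pr(\mathsf B-\bump_j\ge0)\ge c\,\Pr(\mathsf B\ge0).
\end{equation}
The measure $\varpi=-\bump_j''$ on $(0,j)$ is positive. Both $\int(\bump_j')^2$ and $\int\sqrt{\min(s,j-s)}\,\varpi(ds)$ are bounded. By the Cameron--Martin formula and integration by parts,
\[
\Pr(\mathsf B\pm\bump_j\ge0)=\Exp\Bigl[\exp\Bigl(\pm2\int(\mathsf B_s-\Exp\mathsf B_s)\,\varpi(ds)-\int(\bump_j')^2\Bigr);\ \mathsf B\ge0\Bigr].
\]
Given $\mathsf B\ge0$, the process $\mathsf B$ is a three--dimensional Bessel bridge. It is thus the modulus of a Brownian bridge in $\R^3$ from a point of norm $a$ to a random point of norm $z$. By the triangle inequality $\mathsf B_s-\Exp\mathsf B_s\le|\mathsf b_s|$, where $\Exp\mathsf B_s$ is the unconditioned mean and $\mathsf b$ is a bridge in $\R^3$ from $0$ to $0$. Jensen's inequality gives $\Exp\exp(2\int|\mathsf b|\,d\varpi)\le C$ and $\Exp\exp(-2\int|\mathsf b|\,d\varpi)\ge c$. This proves \eqref{eq:curved}.

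Embed $G$ in a Brownian motion. The law of $(G_i-\nu i)_{i\le j}$ has density $e^{-2\nu G_j-\nu^2j}$ with respect to that of $G$. Conditioning on $G_j=a-z$ with $0<z\le1$ and using \eqref{eq:curved} gives \eqref{eq:ballotL}.

For the upper bound, the difference between the Brownian motion and the linear interpolation of $G$ is independent of $G$. It stays below $1+\bump_j$ with probability at least $\prod_{i\ge1}(1-e^{-4\sqrt i})^2>0$. As $\bump_j$ is concave, we may thus replace the barrier $a+\bump_j$ at integer times by the barrier $a+1+2\bump_j$ at all times, losing a constant factor. The proof of \eqref{eq:curved} applies equally to $2\bump_j$, so
\[
\Pr(G\in\mathcal C_j(a,b))\le Ce^{-\nu^2j}\int_0^b\frac{(a+1)(z+1)}{j^{3/2}}e^{-2\nu(a-z)}dz\le C\,ab\,e^{-2\nu(a-b)}\ee_j .
\]
A path within distance $r$ of $\mathcal C_j(a,b)$ lies in $\mathcal C_j(a+r,b+2r)$. Summing over integers $r$, and using $2\nu<3$, gives \eqref{eq:ballotU}.
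\end{proof}

\section{Main theorem}

\subsection*{The one--point upper bound}

Fix an integer $L_0\ge\max(2/\kappa,De^{n_*+1})$. Then $1\le j(L)\le n-n_*$ for $L_0\le L\le x$. Let $L(h)$ be the least integer $L\in[L_0,x]$ for which $\mathcal H_L(h)$ holds, and put $L(h)=\infty$ if there is none.

\begin{proposition}\label{prop:stop}
Let $L\in[L_0,x]$ be an integer, let $j=j(L)$, and let $\Psi$ be $\lambda$--regular on $\R^j$. Then
\[
\Exp[\Psi(P_1(h),\dots,P_j(h));\,L(h)=L]\le C_\lambda e^{-1.01L}\,\Exp\Psi(G).
\]
Under the Riemann hypothesis $1.01$ may be replaced by any $A>0$, with a constant $C_{\lambda,A}$. Moreover $\Pr(L(h)=\infty)\le Ce^{-x}$, and $L(h)$ is always finite when $H=1$.
\end{proposition}

\begin{proof}
For $L=L_0$ use \eqref{eq:t1}. If $L(h)=L>L_0$, then $\mathcal G_j(h)$ holds and $\mathcal H_{L-1}(h)$ fails. Since $j(L-1)\le j+1$, either $\mathcal Z_{L-1}(t_h)$ fails or $R_{j+1}(h)>B_{j+1}$. The first case is covered by \eqref{eq:t3}, and it cannot occur under the Riemann hypothesis. The second is covered by \eqref{eq:t2}. As $e^{n-j}\ge L/(eD)$, the factor gained there is at most $C_Ae^{-AL}$ for every $A$.

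If $L(h)=\infty$, then $\mathcal H_{\lfloor x\rfloor}(h)$ fails, and $j(\lfloor x\rfloor)\le\log D+2$. Take $\Psi=1$, and apply \eqref{eq:t3} with $j=0$ and \eqref{eq:t2} at the first $l$ with $R_l(h)>B_l$. This gives the bound $Ce^{-x}$. When $H=1$ we have $x=\ell$. Then $\mathcal Z_{\lfloor x\rfloor}$ holds trivially, and $R_l$ is bounded for $l\le\log D+2$ while $B_l$ is large.
\end{proof}

\begin{proposition}\label{prop:upper}
There is a constant $C_1$ such that for $1\le y\le\sqrt n$,
\[
\Pr\Bigl(\sup_{0\le h\le1}\sigma\pi S(t_h)-U>m+y+C_1R_*\Bigr)\le Cye^{-2y}.
\]
\end{proposition}

\begin{proof}
In this range $e^{-2\nu y}\le Ce^{-2y}$. Let $\mathcal B$ be the event that
\begin{equation}\label{eq:barrier}
P_j(h)\le\nu j+y+d_j^{1/4}
\end{equation}
for all $1\le j\le n-n_*$ and all $h\in[0,1]$ for which $\mathcal G_j(h)$ holds. Put $a_j=y+1+d_j^{1/4}$. For $i\le j$ we have $d_i\le d_j+\min(i,j-i)$, and so
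\begin{equation}\label{eq:fit}
y+d_i^{1/4}\le a_j+\bump_j(i).
\end{equation}

Suppose that $\mathcal B$ fails, and take a violating pair $(j,h)$ with $j$ minimal. Then \eqref{eq:barrier} holds at $h$ at all earlier times, and at time $j$ it is violated by at most $|Y_j(h)|+2$. By \eqref{eq:fit}, the path $(P_i(h))_{i\le j}$ is within that distance of $\mathcal C_j(a_j,1)$.

Choose $h_0\in e^{-j}\Z\cap[0,1]$ with $|h-h_0|\le e^{-j}$. By \eqref{eq:R}, the event $\mathcal G_j^+(h_0)$ holds, and
\[
|Y_j(h)|+\max_{i\le j}|P_i(h)-P_i(h_0)|\le C\sum_{l=1}^je^{l-j}R_l(h_0)\le C\bigl(r_j+K_j(h_0)\bigr).
\]
Here we used $R_l(h_0)\le r_l+K_j(h_0)$ and $r_l\le r_j+j-l$. Consequently
\[
\Psi_{j,a_j,1}(P_1(h_0),\dots,P_j(h_0))\,e^{CK_j(h_0)}\one\{\mathcal G_j^+(h_0)\}\ge e^{-Cr_j}.
\]
Take a union bound over $j$ and $h_0$. By \eqref{eq:t1}, \eqref{eq:ballotU} and \eqref{eq:ej},
\[
\Pr(\mathcal B^c)\le C\sum_je^{Cr_j}a_je^{-2\nu a_j}\le Cye^{-2y}\sum_jd_j^{1/4}\exp\bigl(Cd_j^{1/40}-d_j^{1/4}\bigr)\le Cye^{-2y}.
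\]

Since $N$ is nondecreasing and $0\le\vartheta'\le\ell$ on $[T,2T+1]$, the supremum of $\sigma\pi S(t_h)$ exceeds its maximum over the grid $(x^{-1}\Z\cap[0,1])\cup\{1\}$ by at most $1$. The chance that $L(h)=\infty$ at some grid point is at most $Cxe^{-x}\le Ce^{-2y}$.

Fix a grid point $h$ and an integer $L\in[L_0,x]$, and let $j=j(L)$. Suppose that $\mathcal B$ holds, that $L(h)=L$, and that $\sigma\pi S(t_h)-U>m+y+C_1R_*-1$. We have $m\ge\nu j$ and $d_j\le\log L$. If $C_1$ is large, Proposition~\ref{prop:approx} and \eqref{eq:fit} show that
\[
(P_i(h))_{i\le j}\in\mathcal C_j(a_j,b),\qquad b=(1+\eta)\frac L2+CL^{3/4}.
\]
Also $e^{-j}\le L/x$. By Proposition~\ref{prop:stop} and \eqref{eq:ballotU}, the probability of all this is at most
\[
Ce^{-1.01L}\,a_jb\,e^{-2\nu(a_j-b)}e^{-j}\le\frac{Cye^{-2y}}{x}\,L^3\exp\Bigl(-\frac L{200}+CL^{3/4}\Bigr).
\]
Summing over $L$ and over the $O(x)$ grid points completes the proof.
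\end{proof}

\subsection*{The tube event and the lower bound}

Let $n_0\ge n_*$ be a large integer, and put
\[
J=\lfloor n\rfloor-n_0,\qquad n'=J-n_0,\qquad L_1=\lceil De^{n-J}\rceil .
\]
Then $j(L_1)=J$ and $e^{n_0}\le L_1\le Ce^{n_0}$. From now on $x$ is large in terms of $n_0$. We write $o(1)$ for a quantity that tends to $0$ when $x\to\infty$ and then $n_0\to\infty$, uniformly in all other variables except $\lambda$.

For $n_0<l\le J$, let $\overline Y_l(h)=\delta_l\lfloor Y_l(h)/\delta_l\rfloor$. Define
\[
V_i(h)=\sum_{l=n_0+1}^{n_0+i}\overline Y_l(h)\quad(i\le n'),\qquad
\mathcal R(h)=\{|\overline Y_l(h)|\le r_l\text{ for }n_0<l\le J\}.
\]
Define $\overline g_l$, $\overline G$ and $\mathcal R^G$ in the same way from the Gaussians $g_l$, and let $G$ now have steps $g_{n_0+1},\dots,g_J$. The $\delta_l$ in this range sum to at most $1$, so
\begin{equation}\label{eq:round}
0\le P_{n_0+i}(h)-P_{n_0}(h)-V_i(h)\le1,\qquad0\le G_i-\overline G_i\le1 .
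\end{equation}

For $1\le y\le2\sqrt n$, the tube event is
\[
\mathcal A(h)=\mathcal R(h)\cap\bigl\{V_i(h)-\nu i\le y-\bump_{n'}(i)\text{ for all }i\le n',\ \ V_{n'}(h)-\nu n'\ge y-2\bigr\}.
\]
Let $\pp$ be the probability of the same event for the Gaussians. We apply the second moment method to
\[
\Xi=\int_0^1\one\{\mathcal A(h)\cap\mathcal H_{L_1}(h)\}\,dh .
\]
Put $R^*=R_*+\sum_{l=1}^{n_0}R_l(0)$. By \eqref{eq:R} we have $|P_{n_0}(h)|\le C_{n_0}R^*$, and $\nu n'\ge m-2n_0-1$. So Proposition~\ref{prop:approx} and \eqref{eq:round} show that
\begin{equation}\label{eq:success}
\Xi>0\quad\Longrightarrow\quad\sup_{0\le h\le1}\sigma\pi S(t_h)-U\ge m+y-C_{n_0}R^* .
\end{equation}

For $h,h'\in[0,1]$, let $s(h,h')$ be the least integer $s\in[n_0,J]$ such that
\[
e^l|h-h'|\ge\exp(d_l^{1/10})\qquad\text{for all }s<l\le J .
\]
After this time the two walks are nearly independent.

\begin{proposition}\label{prop:cells}
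Let $y_l,y_l'\in\delta_l\Z\cap[-r_l,r_l]$, and let $s=s(h,h')$. Then
\begin{equation}\label{eq:cell1}
\Pr\bigl(\overline Y_l(h)=y_l\text{ for }n_0<l\le J\bigr)\ge(1-o(1))\prod_{n_0<l\le J}\Pr(\overline g_l=y_l),
\end{equation}
and
\begin{multline}\label{eq:cell2}
\Pr\bigl(\overline Y_l(h)=y_l\text{ for }n_0<l\le J,\ \ \overline Y_l(h')=y_l'\text{ for }s<l\le J\bigr)\\
\le(1+o(1))\prod_{n_0<l\le J}\Pr(\overline g_l=y_l)\prod_{s<l\le J}\Pr(\overline g_l=y_l').
\end{multline}
\end{proposition}

\begin{proof}
Each Gaussian probability above is at least $\exp(-Cd_l^{1/20})$. The errors in \eqref{eq:BE1} and \eqref{eq:sandwich}, and in \eqref{eq:BE2} for $l>s$, are at most $C\exp(-\frac14d_l^{1/10})$. So the relative error at level $l$ is $O(\exp(-cd_l^{1/10}))$. These errors sum to $o(1)$, because $d_l\ge n_0$.

For \eqref{eq:cell2}, majorize each indicator by its polynomial $f^+$ and apply \eqref{eq:mean}. The expectation under $\PT$ factors over $l$. By Cauchy--Schwarz, the $l$th factor is within $Ce^{-cd_l}$ of the corresponding probability under $\PT$.

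For \eqref{eq:cell1}, let $f_l^\pm$ be the polynomials for the $l$th indicator. As in the Brun--Hooley sieve \cite{FH}, telescoping gives
\[
\prod_l\one\{\overline Y_l(h)=y_l\}\ge\prod_lf_l^+-\sum_l(f_l^+-f_l^-)\prod_{i\ne l}f_i^+ .
\]
Each product on the right is a nonnegative polynomial, so \eqref{eq:mean} applies to it.
\end{proof}

\subsection*{One point lower bound}

We check that the conditions $\mathcal R$ and $\mathcal H_{L_1}$ cost little.

\begin{proposition}\label{prop:remove}
If $\Psi$ is $\lambda$--regular on $\R^{n'}$, then
\[
\Exp[\Psi(\overline G);\,(\mathcal R^G)^c]+\Exp[\Psi(V(h));\,\mathcal R(h)\setminus\mathcal H_{L_1}(h)]\le o(1)\,\Exp\Psi(G).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:round} we may remove the rounding in the argument of $\Psi$, at the cost of a factor $e^\lambda$. A $\lambda$--regular $\psi$ on $\R$ satisfies $\psi(u)\le C_\lambda e^{\lambda|u|}\Exp\psi(g)$. Conditioning on the other steps, we get
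\[
\Exp[\Psi(G);\,|g_l|>r_l-1]\le C_\lambda e^{-r_l}\,\Exp\Psi(G).
\]
Summing over $n_0<l\le J$ handles the first term.

For the second term, $\Psi((P_{n_0+i}-P_{n_0})_i)$ is a $2\lambda$--regular function of $(P_1,\dots,P_J)$. By \eqref{eq:t3}, the event $\mathcal G_J(h)\setminus\mathcal Z_{L_1}(t_h)$ contributes at most $C_\lambda e^{-L_1}\Exp\Psi(G)$.

If $\mathcal G_J(h)$ fails, let $j+1$ be the first index with $R_{j+1}(h)>B_{j+1}$. Replace the increments after time $j$ by zero. On $\mathcal R(h)$ this changes $\Psi$ by a factor of at most $e^{C_\lambda(n-j)^2}$, and we may then apply \eqref{eq:t2}. Restoring the missing increments in the Gaussian expectation costs at most $e^{C_\lambda(n-j)}$, since they all lie in $[-1,1]$ with probability at least $c^{n-j}$. The total contribution is at most
\[
\sum_{0\le j<J}\exp\bigl(C_\lambda(n-j)^2-c(n-j)e^{n-j}\bigr)\,\Exp\Psi(G)=o(1)\,\Exp\Psi(G).\qedhere
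\]
\end{proof}

Take $\Psi=\Psi_{n',y,2}$. It equals $1$ on every path allowed by the tube event, and $\Exp\Psi(G)\le Cye^{-2\nu y}\ee_{n'}$. By \eqref{eq:round}, the event in \eqref{eq:ballotL} with $a=y$ and $j=n'$, together with $\mathcal R^G$, implies the Gaussian tube event. So Proposition~\ref{prop:remove} and \eqref{eq:ej} give
\begin{equation}\label{eq:p}
\pp\ge(c-o(1))\,ye^{-2\nu y}\ee_{n'}\ge c'ye^{-2y}e^{-n'}.
\end{equation}
In particular $\Exp\Psi(G)\le C\pp$. Summing \eqref{eq:cell1} over the tube event, and using Proposition~\ref{prop:remove} again, we obtain
\begin{equation}\label{eq:first}
\Exp\,\Xi\ge(1-o(1))\,\pp .
\end{equation}

\subsection*{Two point bound}

If $s(h,h')=n_0$, then summing \eqref{eq:cell2} gives
\begin{equation}\label{eq:far}
\Pr(\mathcal A(h)\cap\mathcal A(h'))\le(1+o(1))\,\pp^2 .
\end{equation}
If $s=s(h,h')>n_0$, we claim that
\begin{equation}\label{eq:near}
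\Pr(\mathcal A(h)\cap\mathcal A(h'))\le C\,\pp\,\exp\bigl(-(J-s)-\bump_{n'}(s-n_0)\bigr).
\end{equation}
For $s=J$ this is immediate from \eqref{eq:cell2}. For $s<J$ put $i=s-n_0$. On $\mathcal A(h')$, the depth $z=y-(V_i(h')-\nu i)$ is at least $\bump_{n'}(i)$. The remaining path $(V_{i+k}(h')-V_i(h'))_{k\le J-s}$ lies in $\mathcal C_{J-s}(a,3)$, with $a=\lfloor z\rfloor+1$. By \eqref{eq:cell2}, \eqref{eq:round} and \eqref{eq:ballotU}, the left side of \eqref{eq:near} is at most
\[
C\,\pp\sum_{a>\bump_{n'}(i)}ae^{-2\nu a}\ee_{J-s}.
\]
The claim follows from $\nu\ge\frac34$ and \eqref{eq:ej}.

\subsection*{The second moment}

If $s(h,h')=s>n_0$, then $|h-h'|<\exp(d_s^{1/10}-s)$ by minimality. Integrating \eqref{eq:far} and \eqref{eq:near} over $h$ and $h'$, we find
\[
\Exp\,\Xi^2\le(1+o(1))\,\pp^2+C\,\pp\,e^{-J}\sum_{s=n_0+1}^J\exp\bigl(d_s^{1/10}-\bump_{n'}(s-n_0)\bigr).
\]
With $i=s-n_0$ we have $d_s\le n_0+1+\min(i,n'-i)$. So the sum is at most $C\exp((n_0+1)^{1/10})\le Ce^{n_0/2}$. By \eqref{eq:p}, $e^{-J}\le Ce^{-n_0}\pp\,e^{2y}/y$. The Cauchy--Schwarz inequality and \eqref{eq:first} now give
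\begin{equation}\label{eq:PZ}
\Pr(\Xi>0)\ge\frac{(\Exp\,\Xi)^2}{\Exp\,\Xi^2}\ge\frac{1-o(1)}{1+Ce^{-n_0/2}\,e^{2y}/y}.
\end{equation}

\subsection*{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:unit}]
By \eqref{eq:M} and \eqref{eq:mean}, $\Exp R_l(0)\le C$ for all $l\le n_0$. So $R_*$ is tight, and so is $R^*$ for each fixed $n_0$. Combine Proposition~\ref{prop:upper} with \eqref{eq:success} and \eqref{eq:PZ}, taking $y=1$ and $n_0$ large in the last two. This shows that
\begin{equation}\label{eq:tight}
\sup_{0\le h\le1}\sigma\pi S(t_h)-U=m+O_\Pr(1).
\end{equation}

Suppose first that $H=1$. Then $U$ and $R_*$ are bounded. So \eqref{eq:tight} and Proposition~\ref{prop:upper} give the tightness and the upper tail bound in Theorem~\ref{thm:unit}. For the lower tail bound, fix $n_0$ so that the $o(1)$ in \eqref{eq:PZ} is at most $\frac12$ for large $T$. Then $\Pr(\Xi>0)\ge cye^{-2y}$ for $1\le y\le2\sqrt n$. The variable $R^*$ now involves a fixed finite set of primes, so it is bounded. Shifting $y$ by a constant in \eqref{eq:success} completes the proof of Theorem~\ref{thm:unit}.

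For Theorem~\ref{thm:main} it remains to show that $\sigma\pi\overline S-U=O_\Pr(1)$. Selberg \cite[Theorem 4]{Selberg} proved unconditionally that
\[
\int_T^{2T+1}\Bigl|\pi S(t)-\im\sum_{p\le\sqrt T}p^{-1/2-it}\Bigr|^2dt\le CT .
\]
We may therefore replace $\pi S$ by this sum in the definition of $\overline S$. Averaging over the window multiplies the term of $p$ by $O(1/(H\log p))$. By the mean value theorem for Dirichlet polynomials, the primes with $H\log p>1$ contribute a mean square of at most
\[
C\sum_{H\log p>1}\frac1{p(H\log p)^2}\le C .
\]
The other primes give $\int_0^1\sum_{l\le0}Y_l(h)\,dh=U+O(R_*)$, up to a sum over squares of primes whose mean square is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Take $H=1$ and $h=0$. As $\sigma$ is arbitrary, it is enough to consider $\Exp e^{2k\sigma\pi S(\tau)}$ for $k\ge0$. The function $u\mapsto e^{2ku_j}$ is $2k$--regular, and $\Exp e^{2kG_j}=e^{k^2j}$. Propositions~\ref{prop:approx} and~\ref{prop:stop} give
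\[
\Exp e^{2k\sigma\pi S(\tau)}\le C_k\,e^{k^2n}\sum_{L\ge L_0}\exp\bigl(k(1+\eta)L+CkL^{3/4}-1.01L\bigr).
\]
The series converges for $k\le1$. Under the Riemann hypothesis we may replace $1.01$ by $2k+1$, and then it converges for every $k$.

For the lower bound take $\Psi(u)=e^{2ku_{n'}}$, and fix $n_0$ large in terms of $k$. By \eqref{eq:cell1}, \eqref{eq:round} and Proposition~\ref{prop:remove},
\[
\Exp[e^{2kV_{n'}(0)};\,\mathcal R(0)\cap\mathcal H_{L_1}(0)]\ge(e^{-2k}-o(1))\,e^{k^2n'}\ge c_ke^{k^2n}.
\]
On $\mathcal H_{L_1}(0)$, Proposition~\ref{prop:approx} gives $\sigma\pi S(\tau)\ge V_{n'}(0)-C_{n_0}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We have $\vartheta'=\ell/2+O(1)$ on $[T/2,3T]$. So the first supremum equals $\sup S-\inf S+O(1)$, with both extremes taken over $[\tau,\tau+H]$. Now apply Theorem~\ref{thm:main} with both signs.

For the second claim, the classical bound $S(t)=O(\log t)$ gives $\mathfrak g_k-\gamma_k=O(1)$. Hence
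\[
\tfrac\ell2(\mathfrak g_k-\gamma_k)=\pi k-\vartheta(\gamma_k)+O(1).
\]
As $k$ runs over the indices that share one ordinate, $\pi k-\vartheta(\gamma_k)$ runs from $\pi S(\gamma_k-)+2\pi$ to $\pi S(\gamma_k)+\pi$. Between ordinates $S$ decreases. So its supremum and infimum on $[\tau,\tau+1]$ are among the values $S(\gamma_k)$, $S(\gamma_k-)$, $S(\tau)$ and $S(\tau+1)$. By Theorem~\ref{thm:moments} with exponents $\pm\frac12$, the last two are at most $\frac1{2\pi}\log\log T$ in modulus with probability tending to $1$. The claim follows from Theorem~\ref{thm:unit}.
\end{proof}

\end{document}
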